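\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
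\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Thick and Localizing Ideals in Equivariant Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Balmer spectrum of perfect complexes over an arbitrary Tambara functor, and more generally an arbitrary commutative Green functor, for any finite group. When the geometric fixed-point rings are Noetherian, we describe its topology by a valuative rule, classify all localizing ideals, and prove the telescope conjecture. This applies in particular to the derived category of Mackey functors.
\end{abstract}
\maketitle

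\tableofcontents

\section{Introduction}

Schuchardt, Spitz and Wisdom \cite{SSW25} prove that the algebraically closed, or Nullstellensatzian, $G$-Tambara functors are the coinductions $C_e^GF$ of algebraically closed fields $F$. They are motivated by the chromatic Nullstellensatz and by computations of Balmer spectra. The classical link between these subjects is the work of Hopkins, Neeman and Thomason \cite{Hop87,Nee92,Tho97}. It shows that the maps from a commutative ring to algebraically closed fields detect nilpotence of maps of perfect complexes and classify thick subcategories. If the ring is Noetherian, they also classify localizing subcategories.

Nullstellensatzian Tambara functors cannot do the same job. A map $T\to C_e^GF$ is just a ring map $T(G/e)\to F$, and it does not see a complex that vanishes at $G/e$. In this article we determine exactly which points have to be added, and prove the resulting equivariant form of these theorems.

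Let $T$ be a commutative Green functor for a finite group $G$. Write $D(T)$ for the derived category of $T$-modules and $\K(T)$ for its subcategory of perfect complexes. For $H\le G$, the Weyl group $W_GH$ acts on the \emph{geometric fixed-point ring}
\[
\Phi^HT=T(G/H)\Big/\sum_{K<H}\tr_K^HT(G/K).
\]
There is a tensor functor $\Psi^H$ from $\K(T)$ to equivariant perfect complexes over $\Phi^HT$.

\begin{letterthm}[cf. Theorems \ref{thm:nilpotence} and \ref{thm:points}]\label{thm:A}
Let $T$ be any commutative Green functor. A morphism of $\K(T)$ which is killed by every $\Psi^H$ is tensor-nilpotent, and the functors $\Psi^H$ induce a bijection
\[
\coprod_{(H)}\Spec^hH^*(W_GH;\Phi^HT)\longrightarrow\Spc\K(T),
\]
where $(H)$ runs over the conjugacy classes of subgroups of $G$.
\end{letterthm}

To classify thick ideals one also needs the topology, and in particular the specializations between different subgroups. These can be read off from valuations.

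\begin{definition}\label{def:point}
A \emph{geometric point} of $T$ is a tuple $(K,L,\xi,v)$, where
\begin{enumerate}
\item $K\trianglelefteq L\le G$, and $\xi:\Phi^KT\to k$ is an $L/K$-invariant ring map to an algebraically closed field;
\item $L/K$ is an elementary abelian $p$-group if $k$ has characteristic $p$, and is trivial if $k$ has characteristic $0$;
\item $v\in(L/K)\otimes_\Z k$.
\end{enumerate}
Let $\cO\subseteq k$ be a valuation ring containing the image of $\xi$, with residue field $\kappa$. Let $K'/K$ be the common kernel of those characters $\chi:L/K\to\F_p$ for which $\chi(v)\in\cO$. The \emph{degeneration} along $\cO$ is the geometric point $(K',L,\xi',v')$ over $\kappa$, where $\xi'$ is the reduction of $\xi\circ\res_K^{K'}$, and $\chi(v')$ is the reduction of $\chi(v)$ for each character $\chi$ of $L/K'$.
\end{definition}

A geometric point determines a homogeneous prime of $H^*(W_GK;\Phi^KT)$, by restricting a class to $L/K$ and evaluating it on the line through $v$. It therefore determines a point of $\Spc\K(T)$. The maps to Nullstellensatzian Tambara functors correspond to the case $K=L=e$.

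Call $T$ \emph{geometrically Noetherian} if every $\Phi^HT$ is Noetherian. This holds if $T$ is levelwise Noetherian, and also if $T$ is finitely generated as a Green or Tambara functor.

\begin{letterthm}[cf. Theorem \ref{thm:topology}]\label{thm:B}
Let $T$ be geometrically Noetherian. Then $\Spc\K(T)$ is Noetherian, each of its points is represented by a geometric point, and its specialization order is generated by degenerations. Hence the thick ideals of $\K(T)$ correspond to the subsets that are closed under degeneration.
\end{letterthm}

\begin{letterthm}[cf. Theorem \ref{thm:strat}]\label{thm:C}
Let $T$ be geometrically Noetherian. Then the localizing ideals of $D(T)$ correspond to arbitrary subsets of $\coprod_{(H)}\Spec^hH^*(W_GH;\Phi^HT)$, and every smashing ideal is generated by perfect complexes.
\end{letterthm}

The closest earlier work is that of Balmer and Gallauer \cite{BG25} on permutation modules, which gives the Balmer spectrum and the localizing ideals when $T$ is the constant Tambara functor on a field. Dubey and G\'omez \cite{DG25} and G\'omez \cite{Gom25} extend that analysis to constant coefficients in a Noetherian ring. Lau \cite{Lau23} treats equivariant perfect complexes over a ring with group action, following \cite{BCR97} for fields; in our setting this is one open stratum. We take from \cite{BG25} the use of Brauer quotients, elementary abelian sections and twisted cohomology.

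To our knowledge the results are new even for the Burnside functor, for which $D(T)$ is the derived category of all Mackey functors. That category should not be confused with the derived Mackey functors of \cite{PSW22}, or with $G$-spectra, whose Balmer spectrum was recently determined in \cite{OAI26,BHLM26}. Our theorems are algebraic and do not give an equivariant chromatic Nullstellensatz. Without the Noetherian hypothesis, we describe the topology only as an inverse limit.

The main step is a descent theorem (Theorem \ref{thm:descent}). It builds every $T$-module, in finitely many steps, from modules over rings with trivial action attached to elementary abelian sections of $G$. This replaces the permutation Koszul complexes of \cite{BG25}, and it needs neither norms nor any relation between transfers and indices. For a section, the spectrum is a closed subspace of the invariant points of a product of projective lines, and degenerations are limits in that product.

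\subsection{Contents}
Section 2 sets up modules, geometric fixed points and orientation classes. Section 3 lists the results that we quote and proves two formal descent lemmas. Section 4 contains the descent and nilpotence theorems and the elementary abelian case. Section 5 proves the classification and gives examples.

\subsection{Notation and Terminology}
All groups are finite, and all rings and Green functors are commutative. An \emph{elementary} group is one that is trivial or an elementary abelian $p$-group for some $p$. For a ring $R$ with $W$-action, $\underline R$ is the fixed-point functor, $R\rtimes W$ is the skew group ring, and $\Perf(W;R)\subseteq D(R\rtimes W)$ consists of the complexes that are perfect over $R$. We write $\Spec^h$ for homogeneous primes. Supports of compact objects are closed, and $x$ \emph{specializes} to $y$ if $y$ lies in the closure of $x$. We write $\Loc(t)$ for the localizing ideal generated by $t$.

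\section{Primer on Derived Categories of Green Functors}

For a finite $G$-set $X$, let $T_X=T(X\times-)$. These projective modules form an additive tensor category $\cP(T)$, in which
\[
\Hom(T_X,T_Y)=T(X\times Y),\qquad T_X\otimes T_Y=T_{X\times Y},
\]
and each $T_X$ is self-dual. A $T$-module is the same as an additive presheaf on $\cP(T)$; see \cite{Bou97}. Thus $D(T)$ is rigidly-compactly generated, and $\K(T)$ is the idempotent completion of $K^b(\cP(T))$.

An additive tensor functor $F:\cP(T)\to\cP(T')$, where $T'$ may be a Green functor for another group, extends to a coproduct-preserving tensor functor on derived categories. Its right adjoint $F_*$ is precomposition with $F$. It preserves coproducts and satisfies the projection formula $t\otimes F_*M\cong F_*(Ft\otimes M)$.

\subsection{Geometric fixed points}
An element $t\in T(Z)$ gives a $W_GH$-equivariant function $Z^H\to\Phi^HT$, sending $z:G/H\to Z$ to the class of $z^*t$. By the double coset formula, this takes transfers to sums over fibers. So $X\mapsto X^H$ defines a tensor functor $\cP(T)\to\cP(\underline{\Phi^HT})$. Evaluating at the free orbit gives
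\[
\Psi^H:\K(T)\to\Perf(W_GH;\Phi^HT),\qquad T_X\mapsto(\Phi^HT)[X^H].
\]

\begin{definition}
An \emph{elementary section} is a pair $\sigma=(K,L)$ with $K\trianglelefteq L\le G$ and $L/K$ elementary. For an elementary group $E$ acting on a ring $R$, put $R_E=R$ if $E$ is trivial, and
\[
R_E=R/(p,\ gr-r:g\in E,\ r\in R)
\]
if $E$ is a nontrivial $p$-group. Let $R_\sigma=(\Phi^KT)_{L/K}$, and let $F_\sigma:D(T)\to D(\underline{R_\sigma})$ be induced by sending $X$ to the $L/K$-set $X^K$.
\end{definition}

For $K\le H\le L$ we have $\Phi^{H/K}\underline{R_\sigma}=R_\sigma$. Restriction induces a ring map $\Phi^HT\to R_\sigma$: a transfer from $S<H$ maps to zero if $K\not\le S$, and to a multiple of $[H:S]$ otherwise. In particular, the map $\xi'$ in Definition \ref{def:point} is well defined. Comparing the functors on $\cP(T)$ gives
\begin{equation}\label{eq:compat}
\Psi^{H/K}\circ F_\sigma\cong R_\sigma\otimes_{\Phi^HT}\res^{W_GH}_{L/H}\Psi^H(-).
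\end{equation}

\begin{lemma}\label{lem:fg}
A finitely generated Green or Tambara functor is geometrically Noetherian. In particular, every Green functor is a filtered union of geometrically Noetherian ones.
\end{lemma}
\begin{proof}
Every element is an integer combination of transfers of products of restrictions of conjugates of the generators. In the Tambara case the factors may also be norms of such elements. There are finitely many possible factors at level $G/H$, and they generate the ring $\Phi^HT$.
\end{proof}

\subsection{Euler and orientation classes}
Let $V$ be a nonzero complex representation of $G$, with kernel $H$ and real dimension $d$. The reduced cellular chain complex of its one-point compactification is an invertible object $S^V\in\K(T)$. The symmetry of $S^V\otimes S^V$ is the identity, because $U(2)$ is connected. Including the origin gives $a_V:T\to S^V$.

Choose an equivariant triangulation. The points whose stabilizer is not $H$ form a subcomplex of codimension at least two, so all cells of dimension $d$ and $d-1$ have stabilizer $H$. The sum of the oriented top cells is therefore a cycle. It defines $u_V:\Sigma^dT\to S^V$, as in \cite{HHR16}.

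\begin{lemma}\label{lem:top}
With this notation, the following hold.
\begin{enumerate}
\item The map $u_V$ is invertible after restriction to $H$. The map $\Psi^K(u_V)$ is invertible if $K\le H$, and is zero otherwise.
\item Evaluation at $G/H$ induces an isomorphism
\[
\colim_N\Hom(T,\Sigma^{i-Nd}S^{NV})\cong H^i(G/H;T(G/H)),
\]
where the colimit is taken along $u_V$.
\item If $H=e$, then for every $C\in\K(T)$ the functor $\Psi^e$ induces an isomorphism
\[
\colim_N\Hom(T,\Sigma^{-Nd}S^{NV}\otimes C)\cong\Hom(\Psi^eT,\Psi^eC).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), $u_V$ restricts on $H$ to the fundamental class of a sphere with trivial action. If $K\not\le H$, then $K$ fixes no top cell.

For (2), let $W=G/H$ and $B=S^{NV}$. The map in question is induced by $B(G/G)\to B(G/H)^{hW}$, together with the quasi-isomorphism $u_V^N:\Sigma^{Nd}T(G/H)\to B(G/H)$. If $Y$ is a free $W$-set, then $T_Y(G/H)$ is coinduced and has invariants $T_Y(G/G)$. So the map is a quasi-isomorphism for the part of $B$ made of free cells. The other cells have dimension at most $N(d-2)$, and on both sides they contribute homology only in degrees at most $N(d-2)$. We are looking at degree $Nd-i$, which exceeds $N(d-2)+1$ for large $N$.

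In (3), both sides are homological in $C$. For $C=\Sigma^iT_{G/S}$ the claim is (2) for the group $S$.
\end{proof}

\section{Recollections on Tensor Triangular Geometry}

\subsection{Quoted results}
Let $\K$ be a rigid tensor triangulated category. Its thick ideals correspond to the Thomason subsets of $\Spc\K$ \cite{Bal05}. If $\Spc\K$ is Noetherian, these are the specialization-closed subsets, and every closed subset is a support. We use the following facts.

\begin{enumerate}
\item[(F1)] A tensor functor out of $\K$ that detects tensor-nilpotence is surjective on spectra \cite{Bal18}. For a morphism $f$ in a tensor triangulated category, the objects $t$ such that $f^{\otimes n}\otimes t=0$ for some $n$ form a thick subcategory \cite{Bal10}.
\item[(F2)] Consider a multiplicative family of maps from the unit to invertible objects with trivial symmetry. Morphisms in the quotient by their cones are computed by inverting these maps \cite{Bal10,DS14}.
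\item[(F3)] For $S\le G$, restriction $\K(T)\to\K(T|_S)$ is extension of scalars along the separable algebra $T_{G/S}$, which has finite degree. The induced map on spectra has image $\supp T_{G/S}$ and finite discrete fibers, and it carries $\supp C$ onto $\supp\Ind_S^GC$ \cite{Bal16}. The same holds for restriction in $\Perf(W;R)$.
\item[(F4)] The comparison map $\Spc\Perf(W;R)\to\Spec^hH^*(W;R)$ is a homeomorphism for every ring $R$ with $W$-action \cite{Lau23}.
\item[(F5)] If $R$ is Noetherian and the action is trivial, then the ind-completion of $\Perf(W;R)$ is stratified \cite{BBIKP}. For fields this is \cite{BIK11}, and for $W=e$ it is \cite{Nee92}.
\end{enumerate}

Suppose $\cD$ is rigidly-compactly generated with Noetherian spectrum. Each point $x$ has an idempotent $g_x$ \cite{BF11}. Say that $\cD$ is \emph{minimal at $x$} if $g_x\in\Loc(t)$ for every nonzero $t\in\Loc(g_x)$. By \cite{BHS23}, $\cD$ is minimal at every point if and only if it is \emph{stratified}, meaning that supports give a bijection from localizing ideals to subsets of the spectrum. In that case every smashing ideal is generated by compact objects.

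Let $E$ be an elementary abelian $p$-group and put $E^*=\Hom(E,\F_p)$. Each $\chi\in E^*$ gives a complex line, also denoted $\chi$, with Euler class $c_\chi\in H^2(E;\Z)$. If $R$ is an $\F_p$-algebra with trivial action, then $\chi\mapsto c_\chi$ identifies $\Spec^hH^*(E;R)$ with $\Spec^h\Sym_R(E^*)$. A ring map $\xi:R\to k$ and a vector $v\in E\otimes k$ define the homogeneous prime
\[
\ker\bigl(\Sym_R(E^*)\to k[t]\bigr),\qquad \chi\mapsto\chi(v)t,
\]
and every homogeneous prime has this form. This is the prime attached to a geometric point. For $E=e$ we allow any ring $R$ and read $\Sym_R(E^*)=R$.

\subsection{Two descent lemmas}
Here all categories are rigidly-compactly generated with Noetherian spectra, and the functors are coproduct-preserving tensor functors. The first lemma is a case of a general quotient theorem of Sanders \cite{San25}; we include a direct proof.

\begin{lemma}\label{lem:quotient}
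Let $F_i:\cD\to\cD_i$ induce maps $\varphi_i$ on spectra. Suppose the unit of $\cD$ lies in the thick subcategory generated by the objects $F_{i*}M$. If $Y$ is a subset of the spectrum of $\cD$ and every $\varphi_i^{-1}Y$ is specialization-closed, then so is $Y$.
\end{lemma}
\begin{proof}
Suppose a point of $Y$ specializes to $y\notin Y$. Localize $\cD$ at $y$, and each $\cD_i$ accordingly. The hypotheses persist, and $y$ becomes the only closed point. Choose $x\in Y$ whose closure $Z$ is minimal, so that $Z\cap Y=\{x\}$. Let $c$ be compact with support $Z$, and let $e\to1\to f$ be the idempotent triangle of the specialization-closed set $Z'=Z\setminus\{x\}$.

The closed set $\varphi_i^{-1}Z$ is the disjoint union of the specialization-closed sets $\varphi_i^{-1}(x)$ and $\varphi_i^{-1}Z'$, so both are closed. By \cite{Bal07}, $F_ic=c_1\oplus c_2$ with these supports. Then $F_i(f\otimes c)=c_1$ and $F_i(e\otimes c)=c_2$, whence
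\[
\Hom^*(f\otimes c,\ e\otimes c\otimes F_{i*}M)=\Hom^*(c_1\otimes c_2^\vee,M)=0.
\]
By hypothesis this gives $\Hom^*(f\otimes c,e\otimes c)=0$. So $f\otimes c$ is a summand of $c$, and is compact with support $\{x\}$. But $\{x\}$ is not closed, a contradiction.
\end{proof}

\begin{lemma}\label{lem:minimal}
Let $F:\cD\to\cD'$ be given, and let $x$ be a point with exactly one preimage $y$. Suppose $g_x$ lies in the localizing ideal generated by the objects $F_*M$. If $\cD'$ is minimal at $y$, then $\cD$ is minimal at $x$.
\end{lemma}
\begin{proof}
We have $Fg_x=g_y$. Let $t\in\Loc(g_x)$ be nonzero. Since $t=t\otimes g_x$ lies in the localizing ideal generated by the objects $F_*(Ft\otimes M)$, we have $Ft\ne0$. Thus $g_y\in\Loc(Ft)$. By the projection formula, $g_x\otimes F_*M=F_*(g_y\otimes M)$ lies in $\Loc(t)$ for every $M$. Hence so does $g_x=g_x\otimes g_x$.
\end{proof}

\section{Descent to Elementary Sections}

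\subsection{Rings with group action}
The following extends Carlson's induction theorem \cite{Car00} to nontrivial actions on the coefficients.

\begin{lemma}\label{lem:borel}
Let $W$ act on a Noetherian ring $R$. The bounded derived category of all $R\rtimes W$-modules is generated, as a thick subcategory, by the modules $\Coind_E^WN$, where $E\le W$ is elementary and $N$ is an $R_E[E]$-module.
\end{lemma}
\begin{proof}
We induct on $|W|$, the case $W=e$ being trivial. Let $\mathcal T$ be the thick subcategory generated by these modules. By induction it contains every module induced from a proper subgroup.

Let $\zeta\in H^*(W;\Z)$ be the Euler class of the reduced complex regular representation. It restricts to zero on every proper subgroup. Its cone is a shift of the chain complex of the unit sphere, on which $W$ has no fixed point. So for every object $M$, the cone $M/\zeta$ lies in $\mathcal T$.

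If $W$ is not elementary, then $\zeta$ is nilpotent modulo each prime by Quillen's theorem \cite{Qui71}. It is then nilpotent, since it is torsion. So $M$ is a summand of some $M/\zeta^j$, which lies in $\mathcal T$.

Now let $W=E$ be a nontrivial elementary abelian $p$-group. Let $I=\ker(R\to R_E)$, and let $J\subseteq R^E$ be the ideal of transfers from proper subgroups. Then $p\in J$, and $J\zeta=0$ in $H^*(E;R)$ by Frobenius reciprocity. We claim that $I\cap R^E\subseteq\sqrt J$.

Take a prime of $R^E$ containing $J$. By integrality it is the kernel of $\xi|_{R^E}$ for some map $\xi:R\to k$ to a field of characteristic $p$. Let $S$ be the stabilizer of $\xi$. The ring maps $r\mapsto\xi(gr)^{|S|}$, for $g\in E/S$, are distinct and therefore linearly independent. Their sum is
\[
r\longmapsto\xi\Bigl(\tr_S^E\prod_{s\in S}sr\Bigr).
\]
This would vanish if $S$ were proper. Hence $S=E$ and $\xi(I)=0$, proving the claim.

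Each element of $I$ satisfies a monic polynomial whose other coefficients lie in $I\cap R^E$. So there are $f_1,\dots,f_m\in I\cap R^E$ generating an ideal of $R$ that contains a power of $I$. By the claim, $f_i^j\zeta=0$ for some $j$. Thus every $M$ lies in the thick subcategory generated by $M/\zeta$ and $M/f_i$. Repeating this reduces us to the Koszul complex $M/(f_1,\dots,f_m)$. Its homology is killed by a power of $I$, so has a finite filtration by $R_E[E]$-modules.
\end{proof}

\begin{corollary}\label{cor:borel}
For Noetherian $R$, every point of $\Spec^hH^*(W;R)$ comes from $\Spec^h\Sym_{R_E}(E^*)$ for some elementary $E\le W$.
\end{corollary}
\begin{proof}
If a morphism $f$ of $\Perf(W;R)$ vanishes in every $\Perf(E;R_E)$, then $f\otimes_R\Coind_E^WN=0$ for all $N$ as above. By Lemma \ref{lem:borel} and (F1), $f$ is tensor-nilpotent. Now apply (F1) and (F4).
\end{proof}

\subsection{Descent and nilpotence}
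A \emph{family} is a possibly empty set of subgroups closed under subconjugation. A module \emph{vanishes on} a family $\cF$ if it is zero at $G/K$ for all $K\in\cF$. The filtration used in the next proof goes back to Greenlees and May \cite{GM92}.

\begin{theorem}\label{thm:descent}
Let $T$ be geometrically Noetherian and let $\cF$ be a family. Every $T$-module that vanishes on $\cF$ lies in the thick subcategory of $D(T)$ generated by the objects $F_{\sigma*}M$, where $\sigma=(K,L)$ is an elementary section with $K\notin\cF$.
\end{theorem}
\begin{proof}
We use descending induction on $\cF$. If $\cF$ contains every subgroup, there is nothing to prove. Otherwise let $H$ be minimal outside $\cF$, and let $\cF'$ be obtained by adding its conjugates. Write $\mathcal T$ for the thick subcategory in the statement. By induction it contains every module that vanishes on $\cF'$.

Put $R=\Phi^HT$ and $W=W_GH$. For an $R\rtimes W$-module $N$, define a $T$-module by
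\[
N^\flat(X)=\Map_W(X^H,N).
\]
It vanishes on $\cF$ and has value $N$ at $G/H$. So $(-)^\flat$ takes a bounded acyclic complex to a complex whose homology vanishes on $\cF'$. It therefore induces an exact functor
\[
D^b(R\rtimes W)\longrightarrow D(T)/\mathcal T.
\]
Let $E=L/H\le W$ be elementary, and let $N$ be an $R_E[E]$-module. Then $(\Coind_E^WN)^\flat=F_{(H,L)*}\underline N$, which lies in $\mathcal T$. By Lemma \ref{lem:borel}, the functor is zero. Thus every $N^\flat$ lies in $\mathcal T$.

Finally, suppose $M$ vanishes on $\cF$. By Frobenius reciprocity, $M(G/H)$ is an $R\rtimes W$-module. The formula $m\mapsto(z\mapsto z^*m)$ defines a map of modules $M\to M(G/H)^\flat$; it respects transfers because $M$ vanishes at proper subgroups of $H$. This map is an isomorphism at $G/H$, so its kernel and cokernel vanish on $\cF'$. Hence $M\in\mathcal T$.
\end{proof}

\begin{theorem}\label{thm:nilpotence}
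Let $T$ be any Green functor. If $f$ is a morphism of $\K(T)$ with $\Psi^H(f)=0$ for all $H$, then $f$ is tensor-nilpotent.
\end{theorem}
\begin{proof}
By duality we may assume $f:T\to C$. Perfect complexes, morphisms, geometric fixed-point rings and group hypercohomology are all compatible with filtered colimits of Green functors. By Lemma \ref{lem:fg}, we may therefore assume that $T$ is geometrically Noetherian. We induct on $|G|$.

Let $u$ be the orientation class of the regular representation. As $\Psi^e(f)=0$, Lemma \ref{lem:top}(3) gives $u^Nf=0$ for some $N$. Hence $f$ factors through $c\otimes C$, where $c$ is a twist of $\cone(u^N)$.

The homology of $c$ is bounded and vanishes at $G/e$. By Theorem \ref{thm:descent}, $c$ lies in the thick subcategory generated by objects $F_{\sigma*}M$ with $\sigma=(K,L)$ and $K\ne e$. For these sections $|L/K|<|G|$, so $F_\sigma(f)$ is tensor-nilpotent by \eqref{eq:compat} and induction. The projection formula and (F1) now give $f^{\otimes n}\otimes c=0$ for some $n$. Since $f$ factors through $c\otimes C$, we get $f^{\otimes(n+1)}=0$.
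\end{proof}

Write $\V_H(T)=\Spec^hH^*(W_GH;\Phi^HT)$ and $\V(T)=\coprod_{(H)}\V_H(T)$. By (F4), the functors $\Psi^H$ induce a continuous map
\[
\psi:\V(T)\to\Spc\K(T).
\]

\begin{corollary}\label{cor:onto}
The map $\psi$ is surjective. If $T$ is geometrically Noetherian, then $\Spc\K(T)$ is Noetherian, and each of its points is represented by a geometric point.
\end{corollary}
\begin{proof}
Surjectivity follows from Theorem \ref{thm:nilpotence} and (F1). By Corollary \ref{cor:borel}, the spectrum is then a continuous image of finitely many Noetherian spaces $\Spec^h\Sym_{R_\sigma}((L/K)^*)$.
\end{proof}

\subsection{The elementary abelian case}
Let $E$ be a nontrivial elementary abelian $p$-group, and let $R$ be a Noetherian $\F_p$-algebra with trivial action. Then $\V_H(\underline R)=\Spec^h\Sym_R((E/H)^*)$.

Consider the polynomial ring $S=R[a_\chi,u_\chi:\chi\ne0]$, with one weight grading for each $\chi$ and with the homological grading. It acts on twisted morphisms in $\K(\underline R)$ through the Euler and orientation classes, as in \cite{BG25}. Let $\mathbb P$ be the space of homogeneous primes of $S$ that do not contain both $a_\chi$ and $u_\chi$ for any $\chi$. Equivalently, $\mathbb P$ consists of the irreducible closed subsets of $\prod_\chi\mathbb P^1_R$ that are invariant under simultaneous scaling of the coordinates $a_\chi/u_\chi$.

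If $\chi(H)=0$, then $\Psi^H(u_\chi)$ is invertible and $\Psi^H(a_\chi/u_\chi)=c_\chi$. If $\chi(H)\ne0$, then $\Psi^H(a_\chi)$ is invertible and $\Psi^H(u_\chi)=0$. By Corollary \ref{cor:onto},
\begin{equation}\label{eq:au}
\cone(a_\chi)\otimes\cone(u_\chi)=0.
\end{equation}
We therefore have a continuous comparison map $\rho:\Spc\K(\underline R)\to\mathbb P$ \cite{Bal10,DS14}. The prime $\rho(x)$ is generated by the homogeneous elements whose cones are supported at $x$.

\begin{proposition}\label{prop:elementary}
The map $\rho$ is a closed embedding, and $\psi$ is bijective for $\underline R$. A point of $\Spc\K(\underline R)$ specializes to another if and only if they are represented by a geometric point $(H,E,\xi,v)$ and one of its degenerations.
\end{proposition}
\begin{proof}
The composite $\rho\psi$ sends $(H,E,\xi,v)$ to the orbit closure of the point over $\xi$ with coordinates
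\begin{equation}\label{eq:coords}
a_\chi/u_\chi=\begin{cases}\chi(v)&\text{if }\chi(H)=0,\\ \infty&\text{otherwise.}\end{cases}
\end{equation}
The infinite coordinates determine $H$, and the finite ones generate $\Sym_R((E/H)^*)$. So $\rho\psi$ is injective. Since $\psi$ is surjective, $\psi$ is bijective and $\rho$ is injective.

Next we prove a finiteness statement. For a set $J$ of nonzero characters and a perfect complex $C$, put
\[
M_J(C)=\bigoplus_{q\in\mathbb N^J}\Hom^*\bigl(\underline R,\ S^{\sum q_\chi\chi}\otimes C\bigr).
\]
We claim that it is finitely generated over $S_J=R[a_\chi,u_\chi:\chi\in J]$. For $J=\varnothing$ it is the homology of a bounded complex of finite $R$-modules.

Now add a character $\chi$ to $J$, and write $M=M_{J\cup\{\chi\}}(C)$. In $\chi$-weight zero, $M/a_\chi M$ is $M_J(C)$. In positive weights, the long exact sequence of $a_\chi$ embeds it in
\[
\bigoplus_{j\ge0}M_J\bigl(S^{j\chi}\otimes\cone(a_\chi)\otimes C\bigr).
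\]
By \eqref{eq:au}, $u_\chi$ maps each summand isomorphically onto the next. By induction this sum is therefore finite over the Noetherian ring $S_J[u_\chi]$. So is $M/a_\chi M$, and graded Nakayama proves the claim. Write $M(C)$ for the module in which all nonzero characters are used.

Fix $\p\in\mathbb P$ and invert the homogeneous elements outside $\p$. By (F2), graded maps from the unit to twists of $C$ are then given by $M(C)_\p$. Let $Q$ be the tensor product of the cones of a finite set of homogeneous generators of $\p$. Then $\p\in\rho(\supp C)$ if and only if $C\otimes Q$ is nonzero in this localization.

If $M(C\otimes C^\vee)_\p=0$, then $C$ vanishes in the localization. Otherwise, applying Nakayama's lemma to each generator of $\p$ in turn gives $M(C\otimes C^\vee\otimes Q)_\p\ne0$. Hence $\rho(\supp C)$ is the support in $\mathbb P$ of the finite module $M(C\otimes C^\vee)$, and is closed. Every closed subset of the source is a support, so $\rho$ is a closed embedding.

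Finally, a specialization in $\mathbb P$ is a specialization between generic points of invariant closed subsets of $\prod_\chi\mathbb P^1_R$. It is realized by a valuation ring $\cO$ in an algebraically closed field. Conversely, every valuation ring containing $\xi(R)$ gives a specialization in $\mathbb P$. The characters of $E/H$ with $\chi(v)\in\cO$ form a subspace $(E/H')^*$. The limit of \eqref{eq:coords} along $\cO$ has the reduction of $\chi(v)$ as its coordinate for these characters, and $\infty$ for all others. This is the degeneration of Definition \ref{def:point}.
\end{proof}

For $E=e$ and any Noetherian ring $R$, the last two assertions hold as well, since $\Spc\K(\underline R)=\Spec R$.

\section{Classification of Thick and Localizing Ideals}

Call a point of $\Spc\K(T)$ \emph{induced} if it lies in $\supp T_{G/S}$ for some proper subgroup $S$.

\begin{lemma}\label{lem:noninduced}
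Let $T$ be geometrically Noetherian, and let $z\in\Spc\K(T)$ be a point that is not induced. Then $z$ has exactly one preimage under $\psi$. This lies in $\V_H(T)$ for a normal subgroup $H$ with $E=G/H$ elementary. For $\sigma=(H,G)$, exactly one point of $\Spec^h\Sym_{R_\sigma}(E^*)$ maps to $z$.
\end{lemma}
\begin{proof}
Let $x\in\V_H(T)$ be a preimage. The unit is a summand of $\Psi^H(T_{G/N_GH})$, so $H$ is normal. If $x'\in\V_{H'}(T)$ is another preimage, then $H'$ is also normal. Lemma \ref{lem:top}(1), applied to the regular representations of $G/H$ and $G/H'$, gives $H'\le H$ and $H\le H'$.

By Corollary \ref{cor:borel}, $x$ comes from an elementary section $(H,L)$. The unit is a summand of $F_{(H,L)}(T_{G/L})$, so $L=G$. Thus $E$ is elementary, and every preimage of $z$ comes from a homogeneous prime $y$ of $\Sym_{R_\sigma}(E^*)$. It remains to show that $z$ determines $y$.

Let $s=\sum r_\alpha c^\alpha$ be a homogeneous element of this ring, written in terms of Euler classes. Lift $r_\alpha$ to $T(G/H)$, and let $n_\alpha$ be the product of the $E$-translates of the lift. Then
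\[
\sum n_\alpha c^{|E|\alpha}\in H^*(E;T(G/H))
\]
maps to $s^{|E|}$, because $R_\sigma$ has characteristic $p$ unless $E=e$. By Lemma \ref{lem:top}(2), this class is realized by a morphism of $\K(T)$. The cone of that morphism is supported at $z$ if and only if $s\in y$.
\end{proof}

\begin{theorem}\label{thm:points}
For every Green functor $T$, the map $\psi:\V(T)\to\Spc\K(T)$ is bijective. If $T$ is a filtered union of Green functors $T_i$, then $\Spc\K(T)$ is the inverse limit of the spaces $\Spc\K(T_i)$.
\end{theorem}
\begin{proof}
The second statement is continuity of the spectrum \cite{Gal18}. The same statement holds for $\V(-)$, so by Lemma \ref{lem:fg} we may assume that $T$ is geometrically Noetherian. We prove injectivity by induction on $|G|$.

Suppose $\psi(x)=\psi(x')$. By Lemma \ref{lem:noninduced}, we may assume that this point lies in $\supp T_{G/S}$ with $S<G$. Restriction and conjugation give a map $\V(T|_S)\to\V(T)$ that is compatible with $\psi$ and, by (F3), has finite fibers.

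The $W_GH$-set $(G\times_SY)^H$ decomposes over the orbits of $W_GH$ on $(G/S)^H$. This expresses $\Psi^H(\Ind_S^GC)$ as a direct sum of complexes induced from the $\Psi^{H_i}C$, where $H_i\le S$ are conjugates of $H$. By (F3), $\Ind_S^GC$ is therefore supported at $\psi(x)$ if and only if $C$ is supported at the image of some lift of $x$.

Let $B,B'\subseteq\Spc\K(T|_S)$ be the images of the lifts of $x$ and of $x'$. They are finite, and they are nonempty by the case where $C$ is the unit. We have shown that a closed subset meets $B$ if and only if it meets $B'$. Choose a point that is closed in $B\cup B'$. Applying this to its closure shows that it lies in $B\cap B'$. By induction, $x$ and $x'$ have a common lift, so $x=x'$.
\end{proof}

\begin{theorem}\label{thm:topology}
Let $T$ be geometrically Noetherian. A subset $Y\subseteq\Spc\K(T)$ is specialization-closed if and only if, whenever a geometric point represents a point of $Y$, so do all its degenerations. Such subsets correspond bijectively to the thick ideals of $\K(T)$.
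\end{theorem}
\begin{proof}
Let $\varphi_\sigma$ be the map on spectra induced by $F_\sigma$, for $\sigma=(K,L)$. By \eqref{eq:compat}, it sends the point represented by $(H/K,L/K,\xi,v)$ to the point represented by $(H,L,\xi\circ\res^H_K,v)$. This correspondence takes degenerations to degenerations.

A geometric point $(K,L,\xi,v)$ of $T$ comes from $\underline{R_\sigma}$, and so do its degenerations. They are specializations there by Proposition \ref{prop:elementary}, and hence are specializations in $\Spc\K(T)$.

Conversely, suppose $Y$ is closed under degeneration. By Proposition \ref{prop:elementary}, every $\varphi_\sigma^{-1}Y$ is specialization-closed. Theorem \ref{thm:descent}, for the empty family, verifies the hypothesis of Lemma \ref{lem:quotient}. So $Y$ is specialization-closed. The last assertion follows because the spectrum is Noetherian.
\end{proof}

\begin{theorem}\label{thm:strat}
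If $T$ is geometrically Noetherian, then $D(T)$ is stratified. In particular, every smashing ideal of $D(T)$ is generated by perfect complexes.
\end{theorem}
\begin{proof}
We prove minimality at each point $x$, by induction on $|G|$.

\emph{Induced points.} Let $x\in\supp T_{G/S}$ with $S<G$. Localize $D(T)$ at $x$, and localize $D(T|_S)$ accordingly. By (F3), the fiber over $x$ now consists of closed points.

Let $t\in\Loc(g_x)$ be nonzero. Since $g_x\in\Loc(T_{G/S})$, the restriction of $t$ to $S$ is nonzero, and it is supported on this fiber. By induction, $\Loc(\res t)$ contains a compact object $c$ supported at a single point of the fiber. Then $\Ind_S^Gc$ is compact with support $\{x\}$, so it generates $\Loc(g_x)$. It lies in $\Loc(t)$ by the projection formula.

\emph{Other points.} Let $H$ and $\sigma=(H,G)$ be as in Lemma \ref{lem:noninduced}, and put $E=G/H$. By that lemma, \eqref{eq:compat} and Theorem \ref{thm:points}, $x$ has exactly one preimage $y$ under $\varphi_\sigma$, and $y\in\V_e(\underline{R_\sigma})$.

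We first show that $D(\underline{R_\sigma})$ is minimal at $y$. The open stratum $\V_e(\underline{R_\sigma})$ is the locus where the orientation class of the regular representation of $E$ is invertible. By Lemma \ref{lem:top}(3) and (F2), the localization to this stratum embeds fully faithfully in the ind-completion of $\Perf(E;R_\sigma)$. The embedding is bijective on spectra, and its right adjoint preserves the unit. Minimality at $y$ follows from (F5) and Lemma \ref{lem:minimal}.

It remains to check the hypothesis of Lemma \ref{lem:minimal} for $F_\sigma$. Let $c$ be the tensor product of the objects $\cone(u_{\mathbb C[G/N]})$, over the normal subgroups $N$ that do not contain $H$. Let $\cF$ be the family of subgroups of these $N$. By Lemma \ref{lem:top}(1), $x\in\supp c$ and the homology of $c$ vanishes on $\cF$. By Theorem \ref{thm:descent}, $c$ lies in the thick subcategory generated by objects $F_{\tau*}M$, where $\tau=(K,L)$ and $K\notin\cF$.

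The object $g_x\otimes F_{\tau*}M=F_{\tau*}(F_\tau g_x\otimes M)$ is zero unless $x$ is in the image of $\varphi_\tau$. Suppose it is. Then $L=G$ because $x$ is not induced, so $K$ is normal. Moreover $K\le H$, by \eqref{eq:compat} and Theorem \ref{thm:points}. As $K\notin\cF$, also $H\le K$. Thus $\tau=\sigma$.

It follows that $g_x\otimes c$ lies in the localizing ideal generated by the objects $F_{\sigma*}M$. So does $g_x$, since $x\in\supp c$. Lemma \ref{lem:minimal} completes the proof.
\end{proof}

\subsection{Examples}

\begin{example}
Modules over the Burnside functor $\A$ are Mackey functors, and $\Phi^H\A=\Z$ for all $H$. So the derived category of Mackey functors is stratified by
\[
\coprod_{(H)}\Spec^hH^*(W_GH;\Z).
\]
For $G=C_p$, this consists of two copies of $\Spec\Z$ and one further point, represented by $(e,C_p,\Z\to\overline{\F}_p,1)$. This point specializes to the prime $p$ in each copy, as the degenerations $v\to0$ and $v\to\infty$ show. There are no specializations between the two copies.
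\end{example}

\begin{example}
Let $T=\underline k$ for a field $k$ of characteristic $p$. Then $\Phi^HT$ is $k$ for $p$-subgroups $H$, and is zero otherwise. Theorem \ref{thm:A} recovers the decomposition in \cite{BG25}. In particular, a field-like Tambara functor may have a spectrum of positive dimension.
\end{example}

\begin{example}
Let $T=C_e^GF$ be Nullstellensatzian. Then $\Phi^HT=0$ for $H\ne e$, and $H^*(G;\Phi^eT)=F$. The spectrum is one point, in agreement with the Morita equivalence of \cite{SSW25}. The constant Tambara functor on $\mathbb C$ also has a one-point spectrum, although for $G\ne e$ it is shown there not to be Nullstellensatzian.
\end{example}

\end{document}
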